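\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\lla}{{\boldsymbol\lambda}}
\newcommand{\mmu}{{\boldsymbol\mu}}
\newcommand{\nnu}{{\boldsymbol\nu}}
\newcommand{\ppi}{{\boldsymbol\pi}}
\newcommand{\zz}{{\boldsymbol z}}
\newcommand{\slm}{\mathfrak{sl}_m}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

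\title[Uniform degree bounds for invariants and conformal blocks]
{Uniform degree bounds for products of tensor invariants and conformal blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a semisimple group $G$ we prove that the algebra
$\bigoplus_k(V_{k\lambda_1}\otimes\dots\otimes V_{k\lambda_n})^G$ has generators and relations in degrees bounded in terms of $G$ alone. We deduce the same for $\slm$ conformal blocks on the sphere, with arbitrary weights at arbitrary distinct points. There the bound depends only on $m$ and on a bound for the ratio of the total weight to the level.
\end{abstract}

\maketitle

\section{Introduction}

Rim\'anyi and Varchenko \cite{RV} showed that $\slm$ conformal blocks in a tensor power of the vector representation are spanned, for generic marked points, by products of blocks of level one. We ask which products are needed when the representations are arbitrary.

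Fix dominant weights $\lambda_1,\dots,\lambda_n$ and a level $\ell$. The blocks of level $k\ell$ with weights $k\lambda_1,\dots,k\lambda_n$, for $k=0,1,2,\dots$, form a graded algebra. It is the homogeneous coordinate ring of a moduli space of parabolic bundles \cite{P}. For large $\ell$ it is the algebra of invariants
$$
A(\lla)=\bigoplus_{k\geq0}\,(V_{k\lambda_1}\otimes\dots\otimes V_{k\lambda_n})^G .
$$
For $G=SL_m$ and vector representations, $A(\lla)$ is the classical ring of invariants of $n$ points in $\PP^{m-1}$. These algebras need not be generated in degree one, and their Krull dimension grows with $n$.

\medskip

Our main result is that $A(\lla)$ has generators and relations in degrees bounded by a constant that depends only on $G$ (Theorem \ref{thm:main}). Neither the number of points nor the weights enter the bound. The reason is a form of generation in degree one that survives for all weights: every invariant is a polynomial in \emph{covariants} of degree one, whose highest weights lie in a finite set depending only on $G$ (Theorem \ref{thm:one}).

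We then pass to $\slm$ conformal blocks at finite level and at any distinct points. Their algebra has generators and relations in degrees bounded in terms of $m$ and any integer $d$ with $\sum|\lambda_i|\leq md\ell$ (Theorem \ref{thm:cb}). We do not remove the dependence on $d$, and our constants are not explicit.

\medskip

For $SL_2$, Kempe \cite{K} proved that the ring of $n$ points on the line is generated in the lowest degree. Howard, Millson, Snowden and Vakil \cite{HMSV1,HMSV2} bounded and then determined the relations. Uniformity in $n$ is also the theme of Snowden's work on syzygies of Segre products \cite{S}. For points in $\PP^{m-1}$, Howard and McAllister \cite{HM} bounded the degrees of generators by the Krull dimension. They also showed that the Gelfand--Tsetlin degenerations of such weight rings can require generators of degree exponential in $n$. To our knowledge, no bound independent of $n$ was known even for points in $\PP^2$.

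For conformal blocks there are explicit results in small rank \cite{CT,M1,M2} and general finite generation theorems \cite{MY,ZZ}. Bounds linear in the rank for base point freeness of theta bundles were recently obtained in \cite{LB}.

The results of \cite{RV,CT,M2} concern the larger algebra in which all weights are taken together, so that the weights of the factors are unrestricted. For invariants, that larger algebra has a uniform degree bound by Weyl's polarization theorem. The difficulty in $A(\lla)$ is that every factor must have weights proportional to $\lla$ at all $n$ points simultaneously.

\medskip

The proof takes place on one compactification $Y$ of $G$. Each marked point gives a vector bundle on $Y$, and an invariant gives a section of the tensor product of these bundles. Whether that section comes from products is decided by the first $\dim Y$ steps of a resolution, and each term in these steps involves at most $\dim Y$ of the points. This is why $n$ disappears.

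The family we use over $Y$ is a version of Brion's degeneration of the diagonal of a flag variety \cite{Br}. Tensoring resolutions is a standard device in the theory of Castelnuovo--Mumford regularity \cite[\S1.8]{L}. For relations we use Noetherianity up to symmetry, and for conformal blocks we use level-rank duality.

\medskip

\noindent{\bf Conventions.} The ground field is $\C$, and $0\in\N$. A graded algebra is \emph{presented in degree $\leq N$} if it is the quotient of a polynomial ring, with variables of degrees between $1$ and $N$, by an ideal generated in degrees $\leq N$. For subspaces $W,W'$ of an algebra, $W\cdot W'$ denotes the span of all products.

\section{Algebras of invariants and of conformal blocks}

\subsection{The Cartan product.}
Let $G$ be a simply connected semisimple group with fundamental weights $\omega_1,\dots,\omega_r$. Write a weight as $\mu=\sum_j\mu(j)\omega_j$. For dominant $\mu$, let $V_\mu$ be the irreducible module with highest weight $\mu$. For other $\mu$, put $V_\mu=0$.

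The sum $R=\bigoplus_\mu V_\mu$ is the commutative algebra of regular functions on the quotient of $G$ by a maximal unipotent subgroup. It is generated by $V_{\omega_1},\dots,V_{\omega_r}$, and the products $V_\mu\otimes V_\nu\to V_{\mu+\nu}$ are surjective for dominant $\mu,\nu$. The homogeneous components of $R^{\otimes n}$ are
$$
V_\mmu=V_{\mu_1}\otimes\dots\otimes V_{\mu_n},\qquad \mmu=(\mu_1,\dots,\mu_n).
$$
The group $G$ acts diagonally, and $A(\lla)=\bigoplus_kV_{k\lla}^G$ is a subalgebra of $R^{\otimes n}$, graded by $k$.

Let $\|\mu\|$ be the value of $\mu$ on the sum of the positive coroots, and put $\|\mmu\|=\sum_i\|\mu_i\|$. We have $\|\omega_j\|\geq1$, and dual modules have the same value of $\|\cdot\|$. If $V_\gamma\subset V_\mu\otimes V_\nu$, then $\|\gamma\|\leq\|\mu\|+\|\nu\|$.

For a $G$-module $M$, let $M^{\leq u}$ be the sum of its submodules isomorphic to some $V_\gamma$ with $\|\gamma\|\leq u$. Thus $M^{\leq0}=M^G$, and the properties just listed give
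\begin{equation}\label{eq:type}
(M\otimes V_\gamma)^{\leq u}\subset M^{\leq u+\|\gamma\|}\otimes V_\gamma .
\end{equation}

\subsection{Invariants.}

\begin{theorem}\label{thm:main}
There is a number $N(G)$ such that, for every $n$ and all dominant weights $\lambda_1,\dots,\lambda_n$, the algebra $A(\lla)$ is presented in degree $\leq N(G)$.
\end{theorem}

\begin{theorem}\label{thm:one}
There is a number $u(G)$ such that, for all $u\geq u(G)$, all $n$, all $\lla$ and all $k\geq1$,
$$
V_{k\lla}^G\ \subset\ V_{k\lla}^{\leq u}\ \subset\ \big(V_\lla^{\leq u}\big)^k .
$$
\end{theorem}

\begin{example}
Let $G=SL_2$ and $\lla=(\omega_1,\omega_1,\omega_1)$. Regard $V_{k\lla}$ as the space of polynomials of degree $k$ in each of three vectors $y_1,y_2,y_3\in\C^2$, and put $[ij]=\det(y_i,y_j)$. There are no invariants of degree one. The invariant of degree two is
$$
[12][23][31]=\det\big([12]\,y_3,\ [23]\,y_1\big),
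$$
a quadratic polynomial in elements of $V_\lla^{\leq1}$.

For $G=SL_3$ and six vector representations, invariants of degree one exist but do not generate $A(\lla)$, see \cite[Ch.~I]{DO}.
\end{example}

\subsection{Conformal blocks.}\label{sec:cbdef}
Let $V=\C^m$. For a partition $\lambda$, let $S_\lambda$ be the Schur functor and $|\lambda|$ the number of boxes. Fix distinct complex numbers $\zz=(z_1,\dots,z_n)$ and a level $\ell\geq1$. Let $\lambda_1,\dots,\lambda_n$ be partitions with at most $m$ rows and at most $\ell$ columns. Following \cite{FSV} and \cite{RV}, put
$$
e^\zz=\sum_{i=1}^nz_i\,e_{1,m}^{(i)},\qquad
\CB^\ell_\zz(\lla)=\Big\{f\in\Big(\bigotimes_iS_{\lambda_i}V\Big)^{\slm}\ \Big|\ (e^\zz)^{\ell+1}f=0\Big\},
$$
where $e_{1,m}^{(i)}$ is the matrix unit acting on the $i$th factor. The dimension of this space does not depend on $\zz$ \cite{TUY}. Since $e^\zz$ is a derivation of the Cartan product,
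$$
A^\ell_\zz(\lla)=\bigoplus_{k\geq0}\CB^{k\ell}_\zz(k\lla)
$$
is a graded algebra.

\begin{theorem}\label{thm:cb}
For all integers $m\geq2$ and $d\geq1$ there is a number $N(m,d)$ with the following property. If $\sum_i|\lambda_i|\leq md\ell$, then $A^\ell_\zz(\lla)$ is presented in degree $\leq N(m,d)$, for every $n$ and all distinct $z_1,\dots,z_n$.
\end{theorem}

The choice $d=n$ is always allowed. The main content of the theorem is that $n$ may be arbitrarily large compared with $d$.

\section{Vector bundles on a compactification of the group}\label{sec:bundles}

\subsection{Twisted products.}
For $g\in G$ and dominant $\mmu,\nnu$, define the surjection
$$
p_g:V_\mmu\otimes V_\nnu\to V_{\mmu+\nnu},\qquad p_g(x\otimes y)=(gx)\cdot y .
$$
Together these maps form an algebra homomorphism $R^{\otimes n}\otimes R^{\otimes n}\to R^{\otimes n}$. For $h,h'\in G$ we have
\begin{equation}\label{eq:equiv}
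p_g(hx\otimes h'y)=h'\,p_{h'^{-1}gh}(x\otimes y).
\end{equation}
Accordingly, we let $G\times G$ act on $G$ by $(h,h')g=h'gh^{-1}$.

Take $n=1$. The kernels of $p_g$ on the spaces $V_\mu\otimes V_\nu$ form an $\N^{2r}$-graded ideal of $R\otimes R$. Its quotient has Hilbert function $(\mu,\nu)\mapsto\dim V_{\mu+\nu}$, whatever $g$ is.

By Haiman and Sturmfels \cite[Thm.~1.1, Cor.~1.2]{HaS}, the homogeneous ideals of a positively multigraded polynomial ring with a given Hilbert function are parameterized by a projective scheme. Every graded piece of the universal quotient is locally free. Let $\mathcal H$ be the closed subscheme corresponding to ideals of $R\otimes R$ with the Hilbert function above. We obtain a $G\times G$-equivariant morphism $G\to\mathcal H$.

The module $\mathbb V=\bigoplus_jV_{\omega_j}$ is faithful and self-dual, and $G$ is closed in $\End\mathbb V$. Let $Y$ be the normalization of the closure of $G$ in
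$$
\PP(\End\mathbb V\oplus\C)\times\mathcal H .
$$
It is a normal projective $G\times G$-variety that contains $G$ as an open subset. The hyperplane at infinity pulls back to an invariant effective Cartier divisor $\partial$ with support $Y\setminus G$. Fix a $G\times G$-linearized very ample line bundle $\OO(1)$ on $Y$. All these data depend only on $G$.

The universal quotient gives equivariant vector bundles $\E_{\mu,\nu}$ on $Y$, with surjections $V_\mu\otimes V_\nu\otimes\OO_Y\to\E_{\mu,\nu}$. For arbitrary $n$ put
$$
\E_{\mmu,\nnu}=\bigotimes_{i=1}^n\E_{\mu_i,\nu_i},\qquad
V_\mmu\otimes V_\nnu\otimes\OO_Y\twoheadrightarrow\E_{\mmu,\nnu}.
$$
Over $G$ we identify $\E_{\mmu,\nnu}$ with $V_{\mmu+\nnu}\otimes\OO_G$, so that this surjection is $p_g$ at the point $g$.

\subsection{A twist that does not depend on the number of points.}

\begin{lemma}\label{lem:twist}
For every $c\in\N$ there is $e\geq1$ such that, with $\LL=\OO(e)\otimes\OO_Y(c\,\partial)$, the map
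$$
H^0(Y,\LL)\otimes V_\mmu\otimes V_\nnu\longrightarrow H^0(Y,\LL\otimes\E_{\mmu,\nnu})
$$
is surjective for all $n$ and all dominant $\mmu,\nnu$.
\end{lemma}

\begin{proof}
The sum $\bigoplus_{\mu,\nu}\E_{\mu,\nu}$ is a cyclic graded module over the Noetherian sheaf of algebras $\OO_Y\otimes R\otimes R$. Every finitely generated graded module over this sheaf is a quotient of a finite sum of modules $\OO(-s)\otimes R\otimes R$ with $s\geq0$ and with shifted gradings. Build a resolution by such sums, starting with $\OO_Y\otimes R\otimes R$. Let $s_0$ be the largest $s$ that occurs in homological degrees $\leq\dim Y$.

The part of degree $(\mu,\nu)$ is a resolution of $\E_{\mu,\nu}$. It starts with $V_\mu\otimes V_\nu\otimes\OO_Y$, and its terms in degrees $\leq\dim Y$ are finite sums of bundles $\OO(-s)$ with $0\leq s\leq s_0$. The number $s_0$ does not depend on $\mu$ or $\nu$.

Now tensor together the resolutions of $\E_{\mu_1,\nu_1},\dots,\E_{\mu_n,\nu_n}$. All the sheaves are locally free, so we get a resolution
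$$
\dots\to\F_2\to\F_1\to\F_0=V_\mmu\otimes V_\nnu\otimes\OO_Y\to\E_{\mmu,\nnu}\to0 .
$$
In each summand of $\F_j$, at most $j$ of the $n$ factors have positive homological degree, and the other factors are trivial bundles. Hence, for $j\leq\dim Y$, the bundle $\F_j$ is a sum of bundles $\OO(-s)$ with $0\leq s\leq s_0\dim Y$.

By Serre's theorem we can choose $e$ such that $\LL(-s)$ has no higher cohomology for these finitely many $s$. Let $\mathcal Z_j$ be the image of $\F_j\to\F_{j-1}$. The exact sequences $0\to\mathcal Z_{j+1}\to\F_j\to\mathcal Z_j\to0$ give injections
$$
H^1(\LL\otimes\mathcal Z_1)\hookrightarrow H^2(\LL\otimes\mathcal Z_2)\hookrightarrow\dots\hookrightarrow H^{\dim Y+1}(\LL\otimes\mathcal Z_{\dim Y+1})=0 .
$$
The vanishing of the first group proves the lemma.
\end{proof}

\subsection{Invariants extend across the boundary.}
Call a pair $(\mmu,\nnu)$ of dominant $n$-tuples \emph{$c$-balanced} if for some $\theta\in[0,1]$ we have
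\begin{equation}\label{eq:bal}
\sum_{i=1}^n\sum_{j=1}^r\big|\,\mu_i(j)-\theta\,(\mu_i(j)+\nu_i(j))\,\big|\leq c .
\end{equation}
For example, $(a\lla,b\lla)$ is $0$-balanced. An invariant $f\in V_{\mmu+\nnu}^G$ defines a constant section of $\E_{\mmu,\nnu}$ over $G$. By \eqref{eq:equiv}, this section is $G\times G$-invariant.

\begin{lemma}\label{lem:extend}
If $(\mmu,\nnu)$ is $c$-balanced, then every $f\in V_{\mmu+\nnu}^G$ extends to a section of $\E_{\mmu,\nnu}(c\,\partial)$ over $Y$.
\end{lemma}

\begin{proof}
Since $Y$ is normal, a section that does not extend has a pole along some boundary divisor. It then has a pole along a general arc transversal to that divisor. So it suffices to check regularity along each arc $\operatorname{Spec}\C[[t]]\to Y$ whose generic point is an element $g\in G(\C((t)))$.

By the Cartan decomposition, $g=g_1\tau(t)g_2$ with $g_1,g_2\in G(\C[[t]])$ and $\tau$ a one-parameter subgroup. In this proof, weights are weights of $\tau$, so they are integers. Let $h$ be the largest absolute value of a weight of $\mathbb V$. As $\mathbb V$ is self-dual, the divisor $\partial$ has order $h$ on the arc. The bundle $\E_{\mmu,\nnu}$ pulls back to the lattice
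$$
\Lambda_g=p_g\big(V_\mmu\otimes V_\nnu\otimes\C[[t]]\big)\subset V_{\mmu+\nnu}\otimes\C((t)).
$$
We must show that $t^{ch}f\in\Lambda_g$. By \eqref{eq:equiv} we have $\Lambda_g=g_1\Lambda_{\tau(t)}$. Since $f$ is invariant, we may assume that $g=\tau(t)$.

Write $f$ as a sum of monomials in weight vectors of the fundamental modules. Since $f$ has weight zero, we need only monomials of total weight zero. Consider one of them. For each pair $(i,j)$ it has $s=\mu_i(j)+\nu_i(j)$ factors from the copy of $V_{\omega_j}$ at the $i$th point. Let $w_{i,j}$ be the sum of their weights, so that $|w_{i,j}|\leq sh$. If $s>0$, select the $\mu_i(j)$ factors of smallest weight. Their weights add up to at most
$$
\frac{\mu_i(j)}{s}\,w_{i,j}\ \leq\ \theta\,w_{i,j}+|\mu_i(j)-\theta s|\,h .
$$

Let $x\in V_\mmu$ be the product of all the selected factors, and let $y\in V_\nnu$ be the product of the others. Since $\sum w_{i,j}=0$, inequality \eqref{eq:bal} shows that the weight $w$ of $x$ is at most $ch$. Therefore
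$$
t^{ch}\,xy=t^{ch-w}\,p_{\tau(t)}(x\otimes y)\in\Lambda_{\tau(t)} .
$$
Summing over the monomials finishes the proof.
\end{proof}

\section{Invariants are polynomials in covariants of degree one}\label{sec:gen}

\subsection{Splitting an invariant.}

\begin{proposition}\label{prop:split}
For every $c\in\N$ there is $D(c)$ such that, for all $n$ and all $c$-balanced pairs $(\mmu,\nnu)$,
$$
V_{\mmu+\nnu}^G\subset V_\mmu^{\leq D(c)}\cdot V_\nnu^{\leq D(c)} .
$$
\end{proposition}

\begin{proof}
Take $e$ and $\LL$ from Lemma \ref{lem:twist}, and put $B=H^0(Y,\OO(e))$ and $B'=H^0(Y,\LL)$. These finite dimensional $G\times G$-modules depend only on $G$ and $c$. Choose $D=D(c)$ such that every irreducible constituent $V_\gamma\boxtimes V_{\gamma'}$ of $B\otimes B'^*$ has $\|\gamma\|,\|\gamma'\|\leq D$.

Let $f\in V_{\mmu+\nnu}^G$. By Lemma \ref{lem:extend}, multiplication by $f$ is an equivariant map $B\to H^0(Y,\LL\otimes\E_{\mmu,\nnu})$. By Lemma \ref{lem:twist} and complete reducibility, it lifts to an equivariant map
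$$
B\to B'\otimes V_\mmu\otimes V_\nnu .
$$
This is the same as an equivariant map $B\otimes B'^*\to V_\mmu\otimes V_\nnu$. Hence the image of the lift lies in $B'\otimes V_\mmu^{\leq D}\otimes V_\nnu^{\leq D}$.

Choose $\sigma\in B$ that does not vanish at $1\in G$, and evaluate the lift of $\sigma f$ at $1$. Since $p_1$ is the ordinary product, a nonzero multiple of $f$ lies in $V_\mmu^{\leq D}\cdot V_\nnu^{\leq D}$.
\end{proof}

\subsection{Halving the degree.}
To iterate the splitting we must apply it to covariants. We do this by treating the highest weight of a covariant as the weight at one more point. We also allow a bounded shift $\ppi$ of the weights, which will be needed for the relations.

\begin{proposition}\label{prop:half}
For every integer $c\geq1$ there is $u_0(c)$ with the following property. Let $\lla,\ppi$ be dominant $n$-tuples with $\|\ppi\|\leq c$. Let $k\geq2c$, $a=\lfloor k/2\rfloor$ and $b=k-a$. Then for all $u\geq u_0(c)$,
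$$
V_{k\lla-\ppi}^{\leq u}\subset V_{a\lla}^{\leq u}\cdot V_{b\lla-\ppi}^{\leq u} .
$$
\end{proposition}

\begin{proof}
We may assume that $k\lla-\ppi$ is dominant. Then $\pi_i(j)>0$ implies $\lambda_i(j)\geq1$. Since $b\geq c\geq\pi_i(j)$, the tuple $b\lla-\ppi$ is dominant too.

Consider an irreducible submodule $M\cong V_\gamma^*$ of $V_{k\lla-\ppi}$ with $\|\gamma\|\leq u$. Its inclusion is an invariant
$$
f\in(V_{k\lla-\ppi}\otimes V_\gamma)^G .
$$
Put $\theta=a/k$, so that $1/3\leq\theta\leq1/2$. Define dominant weights $\gamma'$ and $\gamma''$ by $\gamma'(j)=\lfloor\theta\gamma(j)\rfloor$ and $\gamma''=\gamma-\gamma'$. With $\rho=\sum_j\omega_j$ we have
$$
\|\gamma'\|\leq u/2,\qquad \|\gamma''\|\leq 2u/3+\|\rho\| .
$$

The $(n+1)$-tuples $(a\lla,\gamma')$ and $(b\lla-\ppi,\gamma'')$ form a $(c+r)$-balanced pair. Indeed, the first $n$ points contribute at most $\theta c$ to \eqref{eq:bal}, and the last contributes at most $r$. Put $D=D(c+r)$. Proposition \ref{prop:split} and \eqref{eq:type} give
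$$
f\in\Big(V_{a\lla}^{\leq D+\|\gamma'\|}\cdot V_{b\lla-\ppi}^{\leq D+\|\gamma''\|}\Big)\otimes V_\gamma .
$$
If $u\geq u_0(c):=3(D+\|\rho\|)$, both superscripts are at most $u$. Contracting $f$ with $V_\gamma^*$ shows that $M\subset V_{a\lla}^{\leq u}\cdot V_{b\lla-\ppi}^{\leq u}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}]
Take $u(G)=u_0(1)$, apply Proposition \ref{prop:half} with $\ppi=0$, and use induction on $k$.
\end{proof}

The same induction with a shift gives the following. If $\|\ppi\|\leq c$, $u\geq\max(u_0(1),u_0(c))$ and $W=V_\lla^{\leq u}$, then
\begin{equation}\label{eq:shift}
V_{k\lla-\ppi}^{\leq u}\subset\sum_{0\leq b<2c,\ b\leq k}W^{k-b}\cdot V_{b\lla-\ppi}^{\leq u} .
\end{equation}

\subsection{Generators.}
Let $W_0$ be a finite dimensional $G$-module. Weyl's polarization theorem \cite[Ch.~II]{W} says that, for every $s$, the algebra $\Sym(W_0^{\oplus s})^G$ is generated by polarizations of invariants of $\dim W_0$ copies of $W_0$. By Hilbert's finiteness theorem, it is therefore generated in degrees bounded independently of $s$.

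\begin{lemma}\label{lem:weyl}
For every $u$ there is $\beta(u)$ with the following property. Let $W=W^{\leq u}$ and $W'=W'^{\,\leq u}$ be finite dimensional $G$-modules. Then the algebra $(\Sym W)^G$, and the module $(\Sym W\otimes W')^G$ over it, are generated in degrees $\leq\beta(u)$.
\end{lemma}

\begin{proof}
Put $W_0=\bigoplus_{\|\gamma\|\leq u}V_\gamma$. The module $W\oplus W'$ is a quotient of some $W_0^{\oplus s}$. So $\Sym(W\oplus W')^G$ is generated in degrees bounded in terms of $u$. Take its parts of degree zero and of degree one in $W'$.
\end{proof}

For a dominant $n$-tuple $\ppi$ and a dominant weight $\gamma$, define the graded $A(\lla)$-module
$$
M(\ppi,\gamma)=\bigoplus_{k\geq0}(V_{k\lla-\ppi}\otimes V_\gamma)^G .
$$

\begin{theorem}\label{thm:gen}
\
\begin{enumerate}
\item The algebra $A(\lla)$ is generated in degrees $\leq\beta(u(G))$.
\item For every $c\geq1$ there is $N_1(c)$, depending only on $G$ and $c$, such that $M(\ppi,\gamma)$ is generated over $A(\lla)$ in degrees $\leq N_1(c)$ whenever $\|\ppi\|\leq c$ and $\|\gamma\|\leq c$.
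\end{enumerate}
\end{theorem}

\begin{proof}
Put $W=V_\lla^{\leq u(G)}$. By Theorem \ref{thm:one}, the image of the equivariant map $\Sym^kW\to V_{k\lla}$ contains all invariants. Hence $(\Sym W)^G\to A(\lla)$ is surjective, and (1) follows from Lemma \ref{lem:weyl}.

For (2) take $u=\max(c,u_0(1),u_0(c))$ and $W=V_\lla^{\leq u}$. By \eqref{eq:type}, the invariants of $V_{k\lla-\ppi}\otimes V_\gamma$ lie in $V_{k\lla-\ppi}^{\leq u}\otimes V_\gamma$. By \eqref{eq:shift}, the module $M(\ppi,\gamma)$ is therefore a quotient of
$$
\bigoplus_{b<2c}\big(\Sym W\otimes W'_b\big)^G,\qquad W'_b=V_{b\lla-\ppi}^{\leq u}\otimes V_\gamma,
$$
where $W'_b$ is placed in degree $b$. Since $W'_b=(W'_b)^{\leq2u}$, Lemma \ref{lem:weyl} shows that $N_1(c)=\beta(2u)+2c$ works.
\end{proof}

\section{Relations}\label{sec:rel}

\subsection{Symmetric ideals.}
Let $S$ be a finitely generated commutative algebra. Every injection $\{1,\dots,n\}\to\{1,\dots,n'\}$ induces a homomorphism $S^{\otimes n}\to S^{\otimes n'}$. A sequence of ideals $I_n\subset S^{\otimes n}$ is \emph{symmetric} if all these homomorphisms send $I_n$ into $I_{n'}$. The following result goes back to Cohen \cite{Co}. For this form see \cite{AH} and \cite{HiS}.

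\begin{theorem}\label{thm:noeth}
For every symmetric sequence there is $n_0$ such that, for all $n\geq n_0$, the ideal $I_n$ is generated by the images of $I_{n_0}$ under the injections $\{1,\dots,n_0\}\to\{1,\dots,n\}$.
\end{theorem}

The theorem is usually stated for a polynomial ring $S$, and the general case follows by taking preimages.

In our applications $S$ is multigraded, a reductive group acts on it rationally and preserves the grading, and the ideals are homogeneous and stable. Then $I_{n_0}$ is generated by finitely many homogeneous irreducible submodules. We may always assume $n\geq n_0$, since adding points of weight zero does not change our algebras.

\subsection{The ideal of the diagonal.}
Write $A=A(\lla)$ and put
$$
J_{a,b}=\ker(A_a\otimes A_b\to A_{a+b}),\qquad J=\bigoplus_{a,b}J_{a,b}.
$$
This is a bigraded ideal of $A\otimes A$.

\begin{proposition}\label{prop:diag}
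There is $N_2$, depending only on $G$, such that $J$ is generated by the spaces $J_{a,b}$ with $a,b\leq N_2$.
\end{proposition}

\begin{proof}
In $(R\otimes R)^{\otimes n}$ consider
$$
I_n=\bigoplus_{\mmu,\nnu}\ \{\xi\in V_\mmu\otimes V_\nnu\ |\ p_g(\xi)=0\ \text{for all}\ g\in G\}.
$$
It is an ideal because each $p_g$ is a homomorphism, and it is $G\times G$-stable by \eqref{eq:equiv}. The sequence $I_n$ is symmetric and depends only on $G$.

By Theorem \ref{thm:noeth} there is $c=c(G)$ with the following property. For $n\geq n_0$, the ideal $I_n$ is generated by submodules
$$
V_\gamma\boxtimes V_{\gamma'}\subset V_\ppi\otimes V_{\ppi'}
\qquad\text{with}\quad\|\ppi\|,\|\ppi'\|,\|\gamma\|,\|\gamma'\|\leq c .
$$

On $G\times G$-invariant elements, $p_g$ does not depend on $g$. Hence $J_{a,b}$ is the space of $G\times G$-invariants in the component of $I_n$ of degree $(a\lla,b\lla)$. Taking invariants is exact, so $J$ is the sum of the images of $A\otimes A$-linear graded maps
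$$
M(\ppi,\gamma)\otimes M(\ppi',\gamma')\to A\otimes A ,
$$
one for each of the generating submodules. By Theorem \ref{thm:gen}(2), we can take $N_2=N_1(c)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}.}
Let $N=\max(2,N_2,\beta(u(G)))$. By Theorem \ref{thm:gen}(1), we have $A=F/K$ for a polynomial ring $F$ with variables of degrees $\leq N$. We show that $K$ needs no generators in any degree $k>N\cdot N!$.

Put $a=N!$ and $b=k-a$. In a monomial of degree $k$, the variables of some degree $j\leq N$ contribute at least $a$ to the total degree. Since $j$ divides $a$, the monomial has a divisor of degree exactly $a$. Thus $F_k=F_a\cdot F_b$.

Let $\tilde A$ be the quotient of $F$ by the ideal generated by the elements of $K$ of degree $<k$. Then $\tilde A_j=A_j$ for $j<k$, and the product $A_a\otimes A_b\to\tilde A_k$ is surjective. The kernel of $\tilde A_k\to A_k$ is therefore the image of $J_{a,b}$.

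By Proposition \ref{prop:diag}, the space $J_{a,b}$ is spanned by multiples of elements $\xi\in J_{a',b'}$ with $a'+b'\leq2N<k$. Multiplying out such a $\xi$ gives zero in $\tilde A_{a'+b'}=A_{a'+b'}$. Hence $J_{a,b}$ maps to zero in $\tilde A_k$, and $\tilde A_k=A_k$. So $N(G)=N\cdot N!$ works. \qed

\section{Generators and relations for conformal blocks}\label{sec:cb}

\subsection{Conformal blocks as a quotient of invariants.}
We may assume that $d\geq2$. If $\CB^{k\ell}_\zz(k\lla)\neq0$, then $m$ divides $k\sum|\lambda_i|$. So we may replace $(\lla,\ell)$ by a multiple, with factor at most $m$, and assume that $m$ divides $\sum|\lambda_i|$.

A rectangular partition $(e^m)$ gives the trivial $\slm$-module. Adding a point with such a partition does not change $A^\ell_\zz(\lla)$. We add points with $0\leq e\leq\ell$, all but at most one of them with $e=\ell$, until
\begin{equation}\label{eq:total}
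\sum_{i=1}^n|\lambda_i|=md\ell .
\end{equation}
From now on $n$ and $\lla$ include the added points.

Let $U\subset V[t]$ be the space of $V$-valued polynomials of degree $<d$. We apply the previous sections to
$$
G=SL(U)\cong SL_{md},\qquad V_{\lambda_i}=S_{\lambda_i}U .
$$
Realize $S_\lambda U$ as a space of polynomials in covectors $\eta_1,\eta_2,\ldots\in U^*$. It is spanned by products with one factor for each column of $\lambda$. The factor for a column of length $s$ is $\langle x,\eta_1\wedge\dots\wedge\eta_s\rangle$ with $x\in\bigwedge^sU$. In this realization the Cartan product is the product of polynomials, and it is functorial in $U$.

Evaluation at $z_i$ is a linear map $U\to V$. Applying it in the $i$th factor, for each $i$, gives a homomorphism of algebras
$$
\ev_\zz:A(\lla)\to\bigoplus_k\ \bigotimes_iS_{k\lambda_i}V .
$$

Choose linear forms $v_{i,s}$ on $\C^\ell$, for $1\leq i\leq n$ and $1\leq s\leq\ell$. To the box of $\lambda_i$ in row $j$ and column $s$, attach the linear form $\eta_{i,j}\otimes v_{i,s}$ on $U\otimes\C^\ell$. By \eqref{eq:total} there are exactly $\dim(U\otimes\C^\ell)$ such forms. Let $\Theta_v$ be their determinant.

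The determinant is $SL(U)$-invariant. It is linear in $\eta_{i,1}\wedge\dots\wedge\eta_{i,j}$ for each column of $\lambda_i$ of length $j$. Hence $\Theta_v\in V_\lla^G$. We use the following form of level-rank duality.

\begin{theorem}[\cite{NT}, \cite{O}]\label{thm:lr}
For all distinct $z_1,\dots,z_n$, the polynomials $\ev_\zz(\Theta_v)$ span $\CB^\ell_\zz(\lla)$.
\end{theorem}

In the geometric language of \cite{O}, see also \cite{Be}, conformal blocks are the sections of a line bundle on the stack of quasi-parabolic $SL_m$-bundles \cite{P}. Level-rank duality says that this space is spanned by the determinant sections attached to parabolic bundles of rank $\ell$ with the transposed partitions. General bundles of rank $\ell$ suffice, because their stack is irreducible. On $\PP^1$ a general one is the subsheaf of $\OO(d-1)^{\oplus\ell}$ cut out by the forms $v_{i,s}$ at the added points, with the flags given by the forms $v_{i,s}$ at the original points. The restriction of its determinant section to the trivial $SL_m$-bundle is $\ev_\zz(\Theta_v)$.

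\begin{proposition}\label{prop:quot}
The image of $\ev_\zz$ is $A^\ell_\zz(\lla)$.
\end{proposition}

\begin{proof}
Condition \eqref{eq:total} also holds for $(k\lla,k\ell)$, with the same $d$. So it is enough to treat degree one. By Theorem \ref{thm:lr}, the image contains $\CB^\ell_\zz(\lla)$.

For the converse, let $\Omega$ span $\bigwedge^{md}U\subset V[t]^{\otimes md}$. It is killed by $\slm$. Consider the operator $T=e_{1,m}t$ on $V[t]$. If $x_1,\dots,x_m$ is the standard basis of $V$, then $T(x_mt^j)=x_1t^{j+1}$, and $T$ kills the other monomials. Thus $T\Omega$ is obtained from $\Omega$ by replacing $x_mt^{d-1}$ with $x_1t^d$, and $T^2\Omega=0$.

The $SL(U)$-invariants of $U^{\otimes md\ell}$ are spanned by the permutations of $\Omega^{\otimes\ell}$. They are therefore killed by $\slm$ and by $T^{\ell+1}$, and they map onto $V_\lla^G$. Evaluation intertwines $T$ with $e^\zz$. Hence $\ev_\zz(V_\lla^G)\subset\CB^\ell_\zz(\lla)$.
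\end{proof}

\subsection{Proof of Theorem \ref{thm:cb}.}
By Theorem \ref{thm:main} and Proposition \ref{prop:quot}, it remains to show that the kernel of $\ev_\zz$ is generated in degrees bounded in terms of $m$ and $d$.

Regard $z_1,\dots,z_n$ as variables of degree zero. Evaluation is then a homomorphism
$$
\ev:(R[z])^{\otimes n}\to\Big(\bigoplus_\mu S_\mu V[z]\Big)^{\otimes n}
$$
that preserves the grading by $n$-tuples of partitions. Put
$$
I_n=\{\xi\ |\ \ev(g\xi)=0\ \text{for all}\ g\in G\}.
$$
These are homogeneous $G$-stable ideals. They form a symmetric sequence that depends only on $m$ and $d$. By Theorem \ref{thm:noeth} there is $c=c(m,d)$ such that, for $n\geq n_0$, the ideal $I_n$ is generated by submodules
$$
V_\gamma\subset V_\ppi[z_1,\dots,z_n]\qquad\text{with}\quad\|\ppi\|,\|\gamma\|\leq c .
$$

The invariants in the component of $I_n$ of degree $k\lla$ are the kernel of $\ev$ on $V_{k\lla}^G[z_1,\dots,z_n]$. This is a map of finitely generated free $\C[z_1,\dots,z_n]$-modules. By Proposition \ref{prop:quot}, its rank at a point with distinct coordinates is $\dim\CB^{k\ell}_\zz(k\lla)$, which does not depend on the point. Its kernel therefore specializes onto the kernel of $\ev_\zz$ at every such point.

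Taking invariants and specializing, we find that $\ker\ev_\zz$ is the sum of the images of $A(\lla)$-linear graded maps $M(\ppi,\gamma)\to A(\lla)$ with $\|\ppi\|,\|\gamma\|\leq c$. By Theorem \ref{thm:gen}(2), it is generated in degrees $\leq N_1(c)$. \qed

\subsection{Conclusion.}
The bounds show that one fixed multiple of the polarization is always projectively normal.

\begin{corollary}
Let $N=N(G)$ and $k_0=N\cdot N!$. Then $A(k_0\lla)$ is generated in degree one for all $n$ and all $\lla$. With $N=N(m,d)$, the same holds for $A^{k_0\ell}_\zz(k_0\lla)$ under the hypotheses of Theorem \ref{thm:cb}.
\end{corollary}

\begin{proof}
As in Section \ref{sec:rel}, a monomial in the generators of degree at least $k_0$ has a divisor of degree $N!$. Removing such divisors $N$ times shows that a monomial of degree at least $2k_0$ has a divisor of degree $k_0$.
\end{proof}

\begin{remark}
Theorem \ref{thm:main} is not special to flag varieties. Let $S$ be a commutative graded $G$-algebra generated by a finite dimensional module $S_1$, for instance the homogeneous coordinate ring of a projective $G$-variety $X$. Sections \ref{sec:bundles}--\ref{sec:rel} apply without change to $R\otimes S$ in place of $R$, once $S_1\oplus S_1^*$ is added to $\mathbb V$ and the degree in $S$ is counted in $\|\ppi\|$ and in \eqref{eq:bal}. It follows that the coordinate rings
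$$
\bigoplus_k(S_{kw_1}\otimes\dots\otimes S_{kw_n})^G
$$
of the quotients $X^n/\!\!/G$ are presented in a degree that is independent of $n$ and of $w_1,\dots,w_n\in\N$.
\end{remark}

The number $d$ enters Theorem \ref{thm:cb} only through the group $SL_{md}$, whose dimension bounds the length of the resolution in Lemma \ref{lem:twist}. We expect that it is not needed, but our method does not show this.

\begin{conjecture}
The bound in Theorem \ref{thm:cb} can be chosen to depend only on $m$.
\end{conjecture}

\begin{thebibliography}{HMSV2}

\bibitem[AH]{AH}
M. Aschenbrenner, C. Hillar.
\newblock Finite generation of symmetric ideals.
\newblock {\em Trans. Amer. Math. Soc. 359 (2007), 5171--5192.}

\bibitem[Be]{Be}
P. Belkale.
\newblock Quantum generalization of the Horn conjecture.
\newblock {\em J. Amer. Math. Soc. 21 (2008), 365--408.}

\bibitem[Br]{Br}
M. Brion.
\newblock The behaviour at infinity of the Bruhat decomposition.
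\newblock {\em Comment. Math. Helv. 73 (1998), 137--174.}

\bibitem[CT]{CT}
A.-M. Castravet, J. Tevelev.
\newblock Hilbert's 14th problem and Cox rings.
\newblock {\em Compos. Math. 142 (2006), 1479--1498.}

\bibitem[Co]{Co}
D. E. Cohen.
\newblock On the laws of a metabelian variety.
\newblock {\em J. Algebra 5 (1967), 267--273.}

\bibitem[DO]{DO}
I. Dolgachev, D. Ortland.
\newblock Point sets in projective spaces and theta functions.
\newblock {\em Ast\'erisque 165 (1988).}

\bibitem[FSV]{FSV}
B. Feigin, V. Schechtman, A. Varchenko.
\newblock On algebraic equations satisfied by hypergeometric correlators in WZW models. II.
\newblock {\em Comm. Math. Phys. 170 (1995), 219--247.}

\bibitem[HaS]{HaS}
M. Haiman, B. Sturmfels.
\newblock Multigraded Hilbert schemes.
\newblock {\em J. Algebraic Geom. 13 (2004), 725--769.}

\bibitem[HiS]{HiS}
C. Hillar, S. Sullivant.
\newblock Finite Gr\"obner bases in infinite dimensional polynomial rings and applications.
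\newblock {\em Adv. Math. 229 (2012), 1--25.}

\bibitem[HM]{HM}
B. Howard, T. McAllister.
\newblock Degree bounds for type-A weight rings and Gelfand--Tsetlin semigroups.
\newblock {\em J. Algebraic Combin. 34 (2011), 237--249.}

\bibitem[HMSV1]{HMSV1}
B. Howard, J. Millson, A. Snowden, R. Vakil.
\newblock The equations for the moduli space of $n$ points on the line.
\newblock {\em Duke Math. J. 146 (2009), 175--226.}

\bibitem[HMSV2]{HMSV2}
B. Howard, J. Millson, A. Snowden, R. Vakil.
\newblock The ideal of relations for the ring of invariants of $n$ points on the line.
\newblock {\em J. Eur. Math. Soc. 14 (2012), 1--60.}

\bibitem[K]{K}
A. B. Kempe.
\newblock On regular difference terms.
\newblock {\em Proc. London Math. Soc. 25 (1894), 343--359.}

\bibitem[L]{L}
R. Lazarsfeld.
\newblock Positivity in Algebraic Geometry I.
\newblock {\em Springer, 2004.}

\bibitem[LB]{LB}
Linear bounds for generalized theta functions.
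\newblock {\em Preprint, arXiv:2612.46892.}

\bibitem[M1]{M1}
C. Manon.
\newblock Coordinate rings for the moduli stack of $SL_2(\C)$ quasi-parabolic principal bundles on a curve and toric fiber products.
\newblock {\em J. Algebra 365 (2012), 163--183.}

\bibitem[M2]{M2}
C. Manon.
\newblock The algebra of $SL_3(\C)$ conformal blocks.
\newblock {\em Transform. Groups 18 (2013), 1165--1187.}

\bibitem[MY]{MY}
H.-B. Moon, S.-B. Yoo.
\newblock Finite generation of the algebra of type A conformal blocks via birational geometry.
\newblock {\em Int. Math. Res. Not. (2021), 4941--4974.}

\bibitem[NT]{NT}
T. Nakanishi, A. Tsuchiya.
\newblock Level-rank duality of WZW models in conformal field theory.
\newblock {\em Comm. Math. Phys. 144 (1992), 351--372.}

\bibitem[O]{O}
R. Oudompheng.
\newblock Rank-level duality for conformal blocks of the linear group.
\newblock {\em J. Algebraic Geom. 20 (2011), 559--597.}

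\bibitem[P]{P}
C. Pauly.
\newblock Espaces de modules de fibr\'es paraboliques et blocs conformes.
\newblock {\em Duke Math. J. 84 (1996), 217--235.}

\bibitem[RV]{RV}
R. Rim\'anyi, A. Varchenko.
\newblock Conformal blocks in the tensor product of vector representations and localization formulas.
\newblock {\em arXiv:0911.3253.}

\bibitem[S]{S}
A. Snowden.
\newblock Syzygies of Segre embeddings and $\Delta$-modules.
\newblock {\em Duke Math. J. 162 (2013), 225--277.}

\bibitem[TUY]{TUY}
A. Tsuchiya, K. Ueno, Y. Yamada.
\newblock Conformal field theory on universal family of stable curves with gauge symmetries.
\newblock {\em Adv. Stud. Pure Math. 19 (1989), 459--566.}

\bibitem[W]{W}
H. Weyl.
\newblock The Classical Groups.
\newblock {\em Princeton University Press, 1939.}

\bibitem[ZZ]{ZZ}
Y. Zhang, M. Zhou.
\newblock Moduli spaces and the algebra of conformal blocks.
\newblock {\em arXiv:2603.17517.}

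\end{thebibliography}
\end{document}
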